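# Energy diffusion in anharmonic crystals with velocity flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a lattice of anharmonic oscillators in any dimension, for example the φ⁴ lattice, in which each velocity changes sign at rate γ > 0. We prove that, at every temperature, the equilibrium energy fluctuations converge under diffusive scaling to the solution of the linear stochastic heat equation. The diffusivity is positive and is given by the Green–Kubo formula. The proof replaces Varadhan's nongradient method by a perturbation argument in the wave number, and uses no spectral gap for the conservative dynamics. We also prove a linear light cone for the classical φ⁴ lattice, uniform in the initial data.

## 1. Introduction

### The model

A configuration is $\omega=(\omega_x)_{x\in\mathbb Z^d}$, with $\omega_x=(q_x,p_x)\in\mathbb R^2$. The formal Hamiltonian is $H=\sum_x h_x$, where

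$$h_x=\tfrac12p_x^2+W(q_x)+\tfrac12\sum_{y\sim x}V(q_y-q_x).$$

We assume one of the following.

* **(A)** $V$ and $W$ are smooth with polynomially bounded derivatives, $V$ is even, and $0<c\le V'',W''\le C$.
* **(B)** (The φ⁴ lattice.) $V(r)=r^2/2$ and $W(q)=q^4/4+\nu q^2/2$, with $\nu\ge0$. Other positive coupling constants reduce to these by scaling.

The system follows Hamilton's equations, and each $p_x$ independently changes sign at rate $\gamma$. The generator is

$$L=\sum_x(A_x+\gamma S_x),\qquad A_x=p_x\partial_{q_x}-(\partial_{q_x}H)\partial_{p_x},\qquad S_xf(\omega)=f(\omega^x)-f(\omega),$$

where $\omega^x$ is $\omega$ with $p_x$ reversed. Let $\mu$ be the Gibbs measure at inverse temperature $\beta$ and $\omega(t)$ the stationary process with marginal $\mu$ (see Section 3). Let $\tau_x$ be the shift, with $\tau_xp_0=p_x$. Then

$$Lh_0=\sum_{i=1}^d(\tau_{-e_i}-1)j_i,\qquad j_i=-\tfrac12(p_0+p_{e_i})V'(q_{e_i}-q_0).$$

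Put $h=h_0-\mu(h_0)$ and $\chi=\sum_x\operatorname{Cov}_\mu(h_0,h_x)>0$. The energy fluctuation field is

$$Y^\varepsilon_t(G)=\varepsilon^{d/2}\sum_xG(\varepsilon x)\,(\tau_xh)(\omega(t/\varepsilon^2)),\qquad G\in\mathcal S(\mathbb R^d).$$

### Results

**Theorem 1.** *Assume (A) or (B), and let $d\ge1$ and $\beta,\gamma>0$.*

*(i) The Green–Kubo limit*

$$\kappa=\lim_{z\downarrow0}\int_0^\infty e^{-zt}\sum_x\mathbb E\big[j_1(\omega(0))\,(\tau_xj_1)(\omega(t))\big]\,dt$$

*exists, and $0<\kappa<\infty$. Put $D=\kappa/\chi$.*

*(ii) For every $\xi\in\mathbb R^d$,*

$$\lim_{t\to\infty}\sum_xe^{i\xi\cdot x/\sqrt t}\operatorname{Cov}\big(h_0(\omega(0)),h_x(\omega(t))\big)=\chi e^{-D|\xi|^2}.$$

*(iii) For every $t_0$, as $\varepsilon\to0$, $Y^\varepsilon$ converges in law in $C([0,t_0];\mathcal S'(\mathbb R^d))$ to the stationary solution of*

$$\partial_tY=D\Delta Y+\sqrt{2\kappa}\,\nabla\cdot\dot{\mathcal W}$$

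*whose marginal is white noise of variance $\chi$. Here $\dot{\mathcal W}$ is vector-valued space-time white noise.*

**Theorem 2.** *In case (B) without noise, in every finite volume and for every initial condition,*

$$\Big|\frac{\partial q_x(t)}{\partial p_y(0)}\Big|\le Ce^{C|t|-|x-y|},\qquad C=C(d,\nu).$$

Theorem 3 in Section 8 treats the unpinned chain, which has two conserved quantities.

Theorem 1 concerns the linearized heat equation. We do not prove the nonlinear hydrodynamic limit, and we do not cover interactions with unbounded $V''$.

### Previous results

Hernández [H] proved the analogue of (iii) for a reversible energy-conserving noise on the velocities, with no Hamiltonian dynamics. His motivation was heat conduction in oscillator systems perturbed by such a noise.

For *harmonic* oscillators this problem is well understood. See [FNO, BaO] for fluctuations, [ES] for disordered chains and [KOS] for the hydrodynamic limit.

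For *anharmonic* oscillators the best result is due to Olla and Sasada [OS]; it is still cited as the state of the art in [KOS]. They prove (iii) for a one-dimensional unpinned chain with $\inf V''/\sup V''>(3/4)^{1/16}$. Their noise is a diffusion that also moves the positions. They need it because Varadhan's method [V] requires a spectral gap for the noise and a sector condition. Both fail for velocity flips, which conserve every $q_x$ and every $p_x^2$.

For anharmonic chains with flips, Bernardin and Olla [BO] proved that the Green–Kubo limit exists and gave bounds on it. To my knowledge, it was not known to govern the spreading of energy. Thus the new parts of Theorem 1 are (ii) and (iii).

For the classical φ⁴ lattice, the known light cone was $t\log^\alpha t$, almost surely in equilibrium [BCDM]. For the quantum model an almost linear cone is proved in [SKK].

### Method

We decompose the dynamics into fibres $\mathcal H_k$ indexed by the wave number, as in the spectral approach to periodic homogenization [BS]. The fibre $\mathcal H_0$ is the usual space of extensive observables [Sp]. There are two main new steps.

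1. Although $L$ has no sector condition, its Yosida approximation $T$ has one (Lemma 4.1).
2. The fibres can be identified so that $T$ depends smoothly on $k$ *in operator norm* (Theorem 5.1). To do this we use the logarithm of an exponentially weighted gradient form as a position operator for observables. The light cone says that $T$ is almost banded in this position. A related localization, by martingale differences, appears in [JLQY].

After these steps, Varadhan's characterization of closed forms is replaced by a short weak compactness argument (Corollary 5.3).

## 2. A linear light cone

For finite $\Lambda$, let $L^\Lambda$ and $P_t^\Lambda$ be the generator and semigroup that keep only the sites and bonds inside $\Lambda$. Differentiating a trajectory in its initial condition, with the flip times fixed, gives tangent vectors $\hat\omega_x(t)=(\hat q_x,\hat p_x)$. A *weight* is a function $w:\mathbb Z^d\to(0,\infty)$ such that $\log w$ is 1-Lipschitz.

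**Proposition 2.1.** *Let $\gamma\ge0$. There is a Hilbert norm $N(z,\cdot)$ on $\mathbb R^2$, smooth in $z=(q,p)$ and invariant under $(p,\hat p)\mapsto(-p,-\hat p)$, such that*

$$|\hat q|+\frac{|\hat p|}{1+|z|^2}\le CN(z,\hat z),\quad N(z,(0,1))\le C,\quad N(z,(1,0))^2\le C(1+W''(q)).\tag{2.1}$$

*Uniformly in $\Lambda$, the weight and the initial data,*

$$\mathbb E\sum_xw_x^2N(\omega_x(t),\hat\omega_x(t))^2\le Ce^{Ct}\sum_xw_x^2N(\omega_x(0),\hat\omega_x(0))^2.\tag{2.2}$$

*Proof.* In case (A) take the Euclidean norm. The linearized equations have bounded nearest-neighbour coefficients and flips are isometries, so Gronwall's lemma applies. Now consider case (B).

*Step 1: the norm.* The vector field $X=(p,-q^3)$ conserves $\rho=(q^4+2p^2)^{1/4}$. Put

$$\alpha_1=q^3\hat q+p\hat p,\quad\alpha_2=q\hat p-2p\hat q,\quad M^2=\alpha_1^2+\alpha_2^2+\hat q^2+\hat p^2,\quad N^2=\frac{M^2}{1+\rho^4}.$$

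Since $q\alpha_1-p\alpha_2=\rho^4\hat q$, we have $(1+\rho^2)|\hat q|\le CM$. The rest of (2.1) is immediate.

Along the linearized flow of $X$, $\dot\alpha_1=0$ and $\dot\alpha_2=-\alpha_1$. Thus

$$M\dot M=-\alpha_1\alpha_2+(1-3q^2)\hat q\hat p=O(M^2).$$

The derivatives of $\alpha_1,\alpha_2$ in $z$ are $3q^2\hat q$, $\hat p$ and $-2\hat q$, all of which are $O(M)$. Hence:

* (a) $|\dot N|\le CN$ along the linearized flow of $X$;
* (b) $\log N(z,\hat z)$ is Lipschitz in $z$, uniformly in $\hat z\ne0$.

*Step 2: removing the force.* Between flips, $\dot p_x=-q_x^3+(Bq)_x$, where $B$ is a nearest-neighbour matrix with absolute row sums at most $b=4d+\nu$. The force $Bq$ is unbounded but oscillates. We absorb it by a change of variables, in the spirit of [HM].

On $\mathbb R^2\setminus\{0\}$ let $\psi_0=2^{-1/2}\arg(\sqrt2p+iq^2)$, with $\arg\in[0,\pi]$. Then

$$\partial_q\psi_0=2pq/\rho^4,\qquad\partial_p\psi_0=-q^2/\rho^4,\qquad X\psi_0=q.$$

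Let $\psi=\vartheta(\rho/\rho_0)\psi_0$, where $\vartheta$ is smooth, vanishes on $[0,1]$ and equals 1 on $[2,\infty)$. Then $\psi$, $\partial_q\psi$ and $X\psi-q$ are bounded, and $|\partial_p\psi|\le C\rho_0^{-2}$. Fix $\rho_0$ so that $|\partial_p\psi|\le1/(6b)$.

By contraction in $\ell^\infty(\Lambda)$, the equations

$$\Phi=B\,(\psi(z_y))_{y\in\Lambda},\qquad z_y=(q_y,p_y-\Phi_y)$$

define a smooth function $\Phi(\omega)$ with $\|\Phi\|_\infty\le C$. Between flips,

$$\dot z_x=X(z_x)+(\Phi_x,\Psi_x),\qquad\Psi=Bq-\dot\Phi.$$

Differentiating the equation for $\Phi$ gives

$$\Psi=B\big((q-X\psi)(z_y)-\Phi_y\,\partial_q\psi(z_y)-\Psi_y\,\partial_p\psi(z_y)\big)_y.$$

Therefore $\|\Psi\|_\infty\le C$.

*Step 3: growth.* Let $N_x=N(z_x,\hat\omega_x)$. By (b), it is comparable to $N(\omega_x,\hat\omega_x)$. The Jacobian $X'$ depends only on $q$, so

$$\tfrac d{dt}\hat\omega_x=X'(z_x)\hat\omega_x+(0,(B\hat q)_x).$$

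By (a), (b) and (2.1), $\dot N_x\le C\sum_{|y-x|\le1}N_y$ between flips.

Suppose a flip at $y$ changes $\Phi$ to $\Phi'$. Then $\psi(z_y)$ changes by at most $C$. For $x\ne y$, $\psi(z_x)$ changes by at most $|\Phi'_x-\Phi_x|/(6b)$. In the supremum norm with weight $e^{|x-y|}$, $B$ has norm at most $3b$. Hence $|\Phi_x'-\Phi_x|\le Ce^{-|x-y|}$. By (b) and reflection invariance, the flip multiplies $N_x^2$ by at most $1+Ce^{-|x-y|}$.

These increments are summable in $y$. So the generator of $(\omega,\hat\omega)$, applied to $\sum w_x^2N_x^2$, is at most a constant times that sum. This proves (2.2). ∎

Theorem 2 follows by taking $\gamma=0$, $w_x=e^{|x-y|}$ and $\hat\omega(0)=\partial_{p_y}$.

Let $\nabla_xf$ be the differential of $f$ in $\omega_x$, measured in the norm dual to $N(\omega_x,\cdot)$. Put

$$\Gamma_w(f)=\sum_xw_x^2|\nabla_xf|^2,\qquad\mathcal E_w(f)=\mu(\Gamma_w(f)).$$

We use three classes of local functions:

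* $\mathcal C$: the $C^1$ functions that are polynomially bounded together with their gradient;
* $\mathcal C^\infty$: the smooth functions with all derivatives polynomially bounded;
* $\mathcal C_c$: the smooth, compactly supported functions of finitely many $\omega_x$.

Applying (2.2) with weight $1/w$, and Cauchy–Schwarz, gives

$$\Gamma_w(P_t^\Lambda f)\le Ce^{Ct}P_t^\Lambda\Gamma_w(f)\tag{2.3}$$

for $f\in\mathcal C_c$ depending on sites in $\Lambda$.

## 3. The equilibrium dynamics

Let $\mu$ be a translation-invariant Gibbs measure with all moments finite; one exists by [LP]. Write $\langle f,g\rangle=\mu(\bar fg)$. Let $\mu_\Lambda$ be conditional expectation given the variables outside $\Lambda$, and $\mu_\Lambda(f;g)$ the conditional covariance.

**Lemma 3.1.** *There is $\delta\in(0,1)$ with the following property. Call $w$* admissible *if $\log w$ is $\delta$-Lipschitz. For finite $\Lambda$, admissible $w$ and $f,g\in\mathcal C$,*

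$$|\mu_\Lambda(f;g)|^2\le C\,\mu_\Lambda\Gamma_w(f)\;\mu_\Lambda\Gamma_{1/w}(g),\tag{3.1}$$

$$\Gamma_w(\mu_\Lambda f)\le C\,\mu_\Lambda\Gamma_w(f).\tag{3.2}$$

*In (3.1) only derivatives in $\Lambda$ are needed.*

*Proof.* The Helffer–Sjöstrand formula [HSj] states that

$$\mu_\Lambda(f;g)=\beta^{-1}\mu_\Lambda(\nabla f\cdot\mathcal A^{-1}\nabla g),\qquad\mathcal A=\beta^{-1}\nabla^*\nabla+\operatorname{Hess}H,$$

where $\nabla$ is the Euclidean gradient in $\Lambda$. Let $\mathsf M$ be diagonal, with entry $1+W''(q_x)$ for $q_x$ and entry 1 for $p_x$. We claim $\mathcal A\ge c\mathsf M$. In case (A) this is clear.

In case (B), the law of $q_x$ given all other variables has density proportional to $\exp(-\beta W(q)-\beta dq^2+aq)$ for some $a$. Uniformly in $a$, this law satisfies a Poincaré inequality, by convexity, and gives mass at most $Cr$ to $[-r,r]$. Hence $Eu^2\le CE(u'^2+W''u^2)$. Applying this to each component proves the claim, since the interaction has nonnegative Hessian.

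The symmetric part of $w^{-1}\mathcal Aw$ differs from $\mathcal A$ by an operator of norm $O(\delta^2)$, because $V''$ is bounded. For small $\delta$ it is at least $c\mathsf M/2$. Thus $\|\mathsf M^{1/2}w^{-1}\mathcal A^{-1}w\mathsf M^{1/2}\|\le C$. With (2.1), this gives (3.1).

For $y\notin\Lambda$,

$$\nabla_y\mu_\Lambda f=\mu_\Lambda\nabla_yf-\beta\,\mu_\Lambda(f;\partial_{q_y}H)\,dq_y,$$

and $|dq_y|\le C$ by (2.1). Bound the first term by Jensen's inequality. For the second, apply (3.1) to $g=\sum_yc_y\partial_{q_y}H$, summed over the outer boundary of $\Lambda$. We have $\sum_{x\in\Lambda}w_x^{-2}|\nabla_xg|^2\le C\sum_yw_y^{-2}|c_y|^2$, so duality gives (3.2). ∎

For $f\in\mathcal C_c$ and large $\Lambda$, (3.2) gives

$$|\mu_\Lambda f(\omega)-\mu_\Lambda f(0)|\le C_f\sum_{y\notin\Lambda}e^{-\delta|y|}(1+q_y^2).$$

So $\mu$ is unique, and $\mu_\Lambda f\to\mu(f)$ in $L^2$ as $\Lambda\uparrow\mathbb Z^d$. In particular $\mu$ has all lattice symmetries, and

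$$|\operatorname{Cov}_\mu(f,g)|^2\le C\,\mathcal E_w(f)\,\mathcal E_{1/w}(g).\tag{3.3}$$

Let $\mathcal B$ be the completion of $\mathcal C$, modulo constants, in the norm $\|f\|_{\mathcal B}^2=\sum_xe^{2\delta|x|}\mu(|\nabla_xf|^2)$. The class $\mathcal C_c$ is dense in it. Derivatives are closable by integration by parts, so (3.3) embeds $\mathcal B$ in the centred functions of $L^2(\mu)$. Elements of $\mathcal B$ are always taken centred. By (3.3),

$$|\langle f,\tau_xg\rangle|\le Ce^{-\delta|x|}\|f\|_{\mathcal B}\|g\|_{\mathcal B}.\tag{3.4}$$

Call an $L^2$ contraction $Z$ *tame* if $Z\mathcal B\subset\mathcal B$ and $\mathcal E_w(Zf)\le C\mathcal E_w(f)$ for all admissible $w$. Such bounds pass to $L^2$ limits, by weak compactness in $\mathcal B$. The reversal $R$ of all velocities is tame.

For any $\Sigma\subset\mathbb Z^d$, let $\Pi_\Sigma$ be the strong limit of the projections $\mu_\Lambda$ as finite sets $\Lambda$ increase to $\Sigma$. By (3.2), $\Pi_\Sigma$ is tame uniformly in $\Sigma$. Also $\nabla_x\Pi_\Sigma f=0$ for $x\in\Sigma$.

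**Lemma 3.2.** *The closure of $L|_{\mathcal C}$ generates a Markov semigroup $P_t$ on $L^2(\mu)$, and $P_t$ is tame with constant $Ce^{Ct}$. Moreover $L^*=RLR$, and on $\operatorname{Dom}L$,*

$$\mathcal D(u):=\operatorname{Re}\langle u,-Lu\rangle=\frac\gamma2\sum_x\|S_xu\|^2.$$

*Proof.* On $\mathcal C$, each $A_x$ is antisymmetric and each $S_x$ is symmetric. This gives the formula for $\mathcal D$, so $L$ is dissipative. It also gives $L^*=RLR$ on $\mathcal C$.

Let $f\in\mathcal C_c$. By (2.3), $P_t^\Lambda f\in\mathcal C$ and $|\nabla_xP^\Lambda_tf|\le C_fe^{Ct-|x|}$. On such functions $L-L^\Lambda$ consists of boundary forces. So, along increasing cubes,

$$\|(L-L^\Lambda)P_t^\Lambda f\|\le o(1)e^{Ct}.$$

For large $m$, it follows that $(m-L)\int_0^\infty e^{-mt}P_t^\Lambda f\,dt\to f$. The Lumer–Phillips theorem gives $P_t$, and Duhamel's formula gives $P_t^\Lambda f\to P_tf$ in $L^2$. Hence $P_t$ is Markov. Integrating (2.3) and passing to the limit gives tameness. Finally, the generators $L^*$ and $RLR$ agree on a core for the latter, so they coincide. ∎

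A stationary solution of the equations of motion is obtained, as usual, as a weak limit of the dynamics in boxes with frozen exterior. These dynamics preserve $\mu$. Since $\mathcal C$ is a core, every stationary solution with marginal $\mu$ is Markov with semigroup $P_t$.

Fix $m$ large and put

$$Q=m(m-L)^{-1},\qquad T=m(1-Q)=-LQ,\qquad[g]^2=\operatorname{Re}\langle g,Tg\rangle.$$

Then $Q$ and $Q^*=RQR$ are tame.

## 4. Fibres, the sector condition and conserved quantities

For $k\in\mathbb R^d$ and $f,g\in\mathcal B$, define

$$\langle f,g\rangle_k=\sum_xe^{ik\cdot x}\langle f,\tau_xg\rangle=\lim_\Lambda\langle F_\Lambda f,F_\Lambda g\rangle,\qquad F_\Lambda=|\Lambda|^{-1/2}\sum_{x\in\Lambda}e^{ik\cdot x}\tau_x,$$

where the limit is along cubes. Let $\mathcal H_k$ be the completion modulo null vectors, with norm $\|\cdot\|_k$. On it, $\tau_x=e^{-ik\cdot x}$.

The limit formula transfers quadratic inequalities from $L^2$ to $\mathcal H_k$, for operators that preserve $\mathcal B$ and commute with shifts. Thus $R,Q,T$ and $P_t$ act on $\mathcal H_k$. By (3.4), $P_t$ is a continuous contraction semigroup there. We still call its generator $L$, and write $[g]_k^2=\operatorname{Re}\langle g,Tg\rangle_k$. Put

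$$\|f\|_*=\sup\{|\langle f,g\rangle_0|:[g]_0\le1\}.$$

**Lemma 4.1.** *In $L^2(\mu)$ and in every $\mathcal H_k$, we have $[Rg]=[g]$ and*

$$\|Tg\|+\|T^*g\|+\|(1-R)g\|\le C[g],\qquad|\langle f,Tg\rangle|\le C[f][g].\tag{4.1}$$

*Moreover $\|S_xf\|_*<\infty$ for $f\in\mathcal C$. In particular $\|j_i\|_*<\infty$.*

*Proof.* It suffices to prove (4.1) in $L^2$. Since $T^*=RTR$, we have $[Rg]=[g]$. Writing $g=Qg+Tg/m$ gives

$$[g]^2=\mathcal D(Qg)+\|Tg\|^2/m.\tag{4.2}$$

This bounds $\|Tg\|$, and hence $\|T^*g\|$. The flips are commuting involutions whose product is $R$. Diagonalizing them gives

$$\|(1-R)u\|^2\le\sum_x\|S_xu\|^2.\tag{4.3}$$

Taking $u=Qg$ and using (4.2) bounds $\|(1-R)g\|$. The sector inequality now follows from Cauchy–Schwarz for $T+T^*$ and the identity

$$T-T^*=(1-R)T+RT(1-R).$$

For the last claim take $k=0$ and $\tilde g=F_\Lambda g$. Splitting $\tilde g=Q\tilde g+T\tilde g/m$, we get

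$$|\langle F_\Lambda S_xf,\tilde g\rangle|\le\|f\|\Big(\sum_y\|S_yQ\tilde g\|^2\Big)^{1/2}+C_f\|T\tilde g\|\le C_f[\tilde g].$$

Let $\Lambda\uparrow\mathbb Z^d$. Finally, $j_i=-\frac12(S_0+S_{e_i})j_i$. ∎

Next we show that energy is the only conserved extensive observable. The argument is a linear relative of the macro-ergodicity results of [FFL, Be].

Let $A=\sum_xA_x$, and let $\mathcal N$ be the span of all $Af$ and $S_xf$ with $f\in\mathcal C^\infty$. Let $X_{xy}=p_y\partial_{p_x}-p_x\partial_{p_y}$. These are the vector fields of the noise in [H]. Here they arise as commutators.

**Lemma 4.2.** *For $f\in\mathcal C^\infty$ and $x\ne y$, both $A_xf$ and $X_{xy}f$ belong to $\mathcal N$.*

*Proof.* A function that is odd in some $p_y$ lies in $\mathcal N$. We may assume that $f$ has a definite parity in each velocity. The operator $A_x$ changes only the parity in $p_x$. So $A_xf\in\mathcal N$, except possibly when $f$ is odd in $p_x$ alone. In that case $A_xf=Af-\sum_{y\ne x}A_yf$, and each $A_yf$ in the sum is odd in $p_x$.

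For neighbours, $[A_x,A_y]=-V''(q_y-q_x)X_{xy}$. Hence $X_{xy}f=-[A_x,A_y](f/V'')\in\mathcal N$. The other $X_{xy}$ are iterated commutators of these. ∎

**Lemma 4.3.** *In $\mathcal H_0$, $\ker T=\mathbb Ch$.*

*Proof.* Since $Lh=0$ in $\mathcal H_0$, we have $Th=0$. Conversely, let $T\phi=0$ and $\ell(f)=\langle\phi,f\rangle_0$. As $\langle h,p_0^2\rangle_0=\beta^{-2}$, we may subtract a multiple of $h$ and assume $\ell(p_0^2)=0$. We show that $\ell=0$.

By Lemma 4.1, $\ell(S_xf)=0$ and $Q^*\phi=\phi$. Therefore $\ell(Lf)=\ell(QLf)=-\ell(Tf)=0$ for $f\in\mathcal C^\infty$. So $\ell$ vanishes on $\mathcal N$.

For centred $g\in\mathcal C^\infty$, the functions $g_y=(p_y^2-\beta^{-1})g$ tend weakly to zero in $\mathcal H_0$ as $y\to\infty$. Indeed, $g_y$ is orthogonal to every function independent of $p_y$. Thus $\|g_y\|_0^2$ is a sum of boundedly many bounded terms. Likewise, the pairing with a fixed local function has boundedly many terms, and each tends to zero by (3.4).

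For distant $y$, $X_{xy}(p_yf)=p_y^2\partial_{p_x}f-p_xf$. Apply $\ell$ and let $y\to\infty$. Using Lemma 4.2 and $\ell(p_y^2)=0$, we obtain

$$\ell(\partial_{p_x}^*f)=0,\qquad\partial_{p_x}^*=-\partial_{p_x}+\beta p_x.$$

With $\partial_{q_x}^*=-\partial_{q_x}+\beta\partial_{q_x}H$, we have $\beta A_x=\partial_{p_x}^*\partial_{q_x}-\partial_{q_x}^*\partial_{p_x}$. Every element of $\mathcal C^\infty$ is the $p_x$-derivative of another. So $\ell(\partial_{q_x}^*f)=0$ as well.

Let $f\in\mathcal C_c$ depend on sites in $\Lambda$, and let $\bar\Lambda$ be $\Lambda$ together with its neighbours. Consider the divergences $\partial_{p_x}^*g$ and $\partial_{q_x}^*g$, with $x\in\Lambda$ and $g\in C_c^\infty(\mathbb R^{2\bar\Lambda})$. An $L^2$ function of $\omega_{\bar\Lambda}$ orthogonal to all of them has zero weak derivatives in $\Lambda$. So $f-\mu_\Lambda f$ is an $L^2$ limit of sums of these divergences.

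The convergence also holds in $\mathcal H_0$. Indeed, a function of $\omega_{\bar\Lambda}$ annihilated by $\mu_\Lambda$ is orthogonal to all but $C_\Lambda$ of its translates. Hence $\ell(f)=\ell(\mu_\Lambda f)$. As $\Lambda\uparrow\mathbb Z^d$, $\mu_\Lambda f\to0$ weakly in $\mathcal B$. Thus $\ell(f)=0$. ∎

## 5. Smooth dependence on the wave number

**Theorem 5.1.** *Let $n\in\mathbb Z^d$ have coprime entries, and let $k\in\mathbb R^d$. There are a Hilbert space $\mathcal K$ and unitary maps $U_s:\mathcal H_{k+sn}\to\mathcal K$, $s\in\mathbb R$, such that*

$$T(s)=U_sTU_s^{-1}\qquad\text{and}\qquad U_sf\quad(f\in\mathcal B)$$

*are smooth in $s$, in norm. Their first two derivatives are bounded by $C_n$ and $C_n\|f\|_{\mathcal B}$ respectively, uniformly in $k$ and $s$.*

*Proof. Step 1: a position operator.* Let $\mathbb L=\{x\in\mathbb Z^d:n\cdot x=0\}$ and choose $v\in\mathbb Z^d$ with $n\cdot v=1$. Put $\theta_x=e^{ik\cdot x}\tau_x$. Let $\mathcal G$ be the completion of $\mathcal B$, modulo null vectors, for

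$$(f,g)=\sum_{y\in\mathbb L}\langle f,\theta_yg\rangle.$$

For $d=1$ this is just the centred part of $L^2(\mu)$. The operator $\theta=\theta_v$ is unitary on $\mathcal G$, and

$$\langle f,g\rangle_{k+sn}=\sum_{l\in\mathbb Z}e^{isl}(f,\theta^lg).\tag{5.1}$$

Let $a=\delta/(2|n|)$ and define

$$\mathfrak e_\pm(f)=\sum_le^{\pm2al}\,\mu\Big(\Big|\sum_{y\in\mathbb L}\nabla_{lv}\theta_yf\Big|^2\Big)\le C\|f\|_{\mathcal B}^2.$$

Put $w_x=e^{an\cdot x}$ and $F=|I|^{-1/2}\sum_{y\in I}\theta_y$, where $I$ runs through increasing boxes of $\mathbb L$. Then $\langle Ff,Fg\rangle\to(f,g)$ and $\mathcal E_{w^{\pm1}}(Ff)\to\mathfrak e_\pm(f)$. So (3.3) gives

$$|(f,g)|^2\le C\,\mathfrak e_-(f)\,\mathfrak e_+(g).\tag{5.2}$$

For $\phi\in\mathcal C_c$ and any coordinate derivative $\partial$, we have $\langle\phi,\sum_y\partial\theta_yf\rangle=(\partial^*\phi,f)$. Hence $\mathfrak e_+$ is well defined and closable on $\mathcal G$. Let $K\ge0$ be the self-adjoint operator of its closure. By (5.2), $K$ is injective, and

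$$\|K^{-1/2}f\|^2\le C\mathfrak e_-(f),\qquad f\in\mathcal B.\tag{5.3}$$

Also $\theta^{-1}K\theta=e^{2a}K$. Let $E_l$ be the spectral projection of $K$ on $[e^{2al},e^{2a(l+1)})$. Then

$$\sum_lE_l=1,\qquad\theta E_l=E_{l+1}\theta,\qquad\|E_lf\|\le Ce^{-a|l|}\|f\|_{\mathcal B}.\tag{5.4}$$

*Step 2: tame operators are almost banded.* Suppose $Z$ and $Z^*$ are tame and commute with the shifts in $\mathbb L$. Applying their bounds to $Ff$ shows that $Z$ is a contraction on $\mathcal G$ with $\|K^{1/2}Zg\|\le C\|K^{1/2}g\|$. The same holds for $Z^*$. Using $Z$ for $l\ge l'$ and $Z^*$ for $l<l'$, we get

$$\|E_lZE_{l'}\|\le Ce^{-a|l-l'|}.\tag{5.5}$$

*Step 3: the maps $U_s$.* Let $\mathcal K=E_0\mathcal G$. Let $\mathcal G_1\subset\mathcal G$ be the Banach space with norm $\sum_l\|E_lg\|$. Define a contraction $U_s:\mathcal G_1\to\mathcal K$ by

$$U_sg=\sum_le^{-isl}\theta^{-l}E_lg.$$

By (5.4) and (5.1), for $f,g\in\mathcal B$,

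$$(U_sf,U_sg)=\sum_{l,l'}e^{is(l-l')}(E_lf,E_l\theta^{l-l'}g)=\langle f,g\rangle_{k+sn}.$$

So $U_s$ induces an isometry from $\mathcal H_{k+sn}$ into $\mathcal K$.

By (5.5), $Q$ is bounded on $\mathcal G_1$. It commutes with $\theta$, and $U_s\theta=e^{-is}U_s$. Therefore $U_sQg=Q(s)U_sg$, where

$$Q(s)=\sum_le^{-isl}\theta^{-l}E_lQE_0.$$

The series for $Q(s)$ and $U_sf$ have exponentially decaying coefficients. This gives the smoothness and the bounds.

*Step 4: surjectivity.* Since $U_s$ is the identity on $\mathcal K$, it suffices to approximate each $\phi\in\mathcal K$ by elements of $\mathcal B$ in the norm of $\mathcal G_1$.

Let $\Pi_b=\Pi_{\{x:n\cdot x<-b\}}$. These projections satisfy (5.5) uniformly in $b$. They fix any given local function once $b$ is large, so $\Pi_b\to1$ strongly on $\mathcal G$. By dominated convergence, $\Pi_b\phi\to\phi$ in $\mathcal G_1$.

Now fix $b$. For $f\in\mathcal B$, the gradient of $\Pi_bf$ vanishes on $\{n\cdot x<-b\}$. Hence

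$$\mathfrak e_-(\Pi_bf)\le e^{4ab}\mathfrak e_+(\Pi_bf)\le C_b\,\mathfrak e_+(f).$$

With (5.3), this gives $\|\Pi_bf\|_{\mathcal G_1}^2\le C_b\mathfrak e_+(f)$. Choose $f_i\in\mathcal B$ converging to $\phi$ in the form norm of $K$. Then $\Pi_bf_i\in\mathcal B$ converges to $\Pi_b\phi$ in $\mathcal G_1$. ∎

For $f\in\mathcal K$, write $[f]_{(s)}^2=\operatorname{Re}(f,T(s)f)$.

**Lemma 5.2.** *We have*

$$\big|[f]_{(s)}-[f]_{(0)}\big|\le C_n|s|\,\|f\|,\qquad|(f,T'(s)g)|\le C_n\big([f]_{(s)}\|g\|+\|f\|[g]_{(s)}\big).$$

*Proof.* A nonnegative function $\varphi$ on $\mathbb R$ satisfies $\varphi'^2\le2\|\varphi''\|_\infty\varphi$. Let $t(s)=(f,T(s)f)$. By (4.1), the functions $\operatorname{Re}t$ and $C\operatorname{Re}t+\operatorname{Im}t$ are nonnegative. Hence $|t'(s)|\le C_n[f]_{(s)}\|f\|$, which implies the first claim.

Polarizing with $rf$ and $g/r$ gives

$$|(f,T'g)|\le C_n\big(r[f]_{(s)}+[g]_{(s)}/r\big)\big(r\|f\|+\|g\|/r\big).$$

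Optimize over $r>0$ and use the arithmetic–geometric mean inequality. ∎

**Corollary 5.3.** *Let $g_s\in\mathcal H_{sn}$ satisfy $\|g_s\|_{sn}\le1$, $[g_s]_{sn}\le|s|$ and $\langle h,g_s\rangle_{sn}=0$. Then, for every $f\in\mathcal B$,*

$$\limsup_{s\to0}|s|^{-1}|\langle f,g_s\rangle_{sn}|\le C_n\|f\|_*.$$

*Proof.* Use Theorem 5.1 with $k=0$, and identify $\mathcal K$ with $\mathcal H_0$ through $U_0$. Put $\tilde g_s=U_sg_s$. By Lemma 5.2, $[\tilde g_s]_0\le C_n|s|$.

Every weak limit point of $\tilde g_s$ therefore lies in $\ker T$. It is also orthogonal to $h$, because $U_sh\to h$. By Lemma 4.3, $\tilde g_s\to0$ weakly. With $f'=\partial_sU_sf|_{s=0}$,

$$\langle f,g_s\rangle_{sn}=\langle f,\tilde g_s\rangle_0+s\langle f',\tilde g_s\rangle_0+O(s^2).$$

The first term is at most $C_n|s|\,\|f\|_*$ in modulus, and the second is $o(s)$. ∎

## 6. The Green–Kubo formula and the resolvent limit

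We use the algebraic identity

$$(z-L)^{-1}=\Big(1+\frac{z'}m\Big)^2(z'+T)^{-1}-\frac{z'+m}{m^2},\qquad z'=\frac{zm}{m-z},\quad0<z<m.\tag{6.1}$$

**Lemma 6.1.** *The limit $\kappa$ exists in $[0,\infty)$. For every $\eta\in(0,1)$ there are real $f_1,\dots,f_d\in Q\mathcal B$ such that $\tilde j_i=j_i+Lf_i$ lies in $\mathcal B$ and*

$$\|\tilde j_i\|_*\le\eta,\qquad[f_i]_0\le C,\qquad\langle f_i,j_l\rangle_0=\kappa\delta_{il}+O(\eta).$$

*Proof.* Complete $\mathcal H_0/\ker T$ in the norm $[\cdot]_0$. On this space the form of $T$ is bounded and coercive, and $j_i$ is a bounded functional, by Lemma 4.1. By the Lax–Milgram theorem and density, there are real $g_i\in\mathcal B$ with $[g_i]_0\le C$ and $\|j_i-Tg_i\|_*\le\eta$. Take $f_i=Qg_i$. Then $Lf_i=-Tg_i$, and $[f_i]_0\le C$ by (4.1).

Let $y=(z'+T)^{-1}j_l$. Then $z'\|y\|_0^2+[y]_0^2\le\|j_l\|_*[y]_0$. By (6.1), $u_z=(z-L)^{-1}j_l$ therefore satisfies $[u_z]_0\le C$ and $z\|u_z\|_0\to0$ as $z\to0$. Using $Rj_i=-j_i$ and $RL=L^*R$,

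$$\langle j_i,u_z\rangle_0=-\langle R\tilde j_i,u_z\rangle_0+\langle Rf_i,zu_z-j_l\rangle_0=\langle f_i,j_l\rangle_0+O(\eta)+o(1).$$

Since $\eta$ is arbitrary, the left side converges. By lattice symmetry its limit is $\kappa\delta_{il}$. Dissipativity gives $\kappa\ge0$. ∎

Define the corrected energy

$$v=h+\sum_i(\tau_{-e_i}-1)f_i,\qquad\text{so that}\qquad Lv=\sum_i(\tau_{-e_i}-1)\tilde j_i.\tag{6.2}$$

**Proposition 6.2.** *Let $\lambda>0$ and $\xi\in\mathbb R^d$, and let $u=(\lambda-\varepsilon^{-2}L)^{-1}h$ in $\mathcal H_{\varepsilon\xi}$. Then, as $\varepsilon\to0$,*

$$\Big\|u-\frac h{\lambda+D|\xi|^2}\Big\|_{\varepsilon\xi}\to0.$$

*Proof.* We omit the subscript $\varepsilon\xi$. We have $\|u\|\le C$ and $[u]^2\le\|u\|\|Lu\|\le C\varepsilon^2$. We first prove

$$\langle h,u\rangle\to\frac\chi{\lambda+D|\xi|^2}.\tag{6.3}$$

*Rational directions.* Let $\xi\ne0$ be a multiple of an integer vector. Write $u=ch+g$ with $g\perp h$. Theorem 5.1 and Lemma 5.2 give $[h]\le C\varepsilon$. So $\|g\|\le C$ and $[g]\le C\varepsilon$.

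Testing the resolvent equation against $Rv$ gives

$$\lambda\langle Rv,u\rangle-\varepsilon^{-2}c\langle Rv,Lh\rangle-\varepsilon^{-2}\langle RLv,g\rangle=\langle Rv,h\rangle.$$

Put $\zeta_i=e^{\mathrm i\varepsilon\xi_i}-1$. Since $Rv=h+O(\varepsilon)$, the first term is $\lambda\chi c+o(1)$ and the right side is $\chi+o(1)$. By parity and Lemma 6.1,

$$-\varepsilon^{-2}\langle Rv,Lh\rangle=\varepsilon^{-2}\sum_{i,l}\bar\zeta_i\zeta_l\langle f_i,j_l\rangle=\kappa|\xi|^2+O(\eta)+o(1).$$

By (6.2) and Corollary 5.3,

$$\varepsilon^{-2}|\langle RLv,g\rangle|\le C\varepsilon^{-1}\sum_i|\langle R\tilde j_i,g\rangle|\le C\eta+o(1),$$

with $C$ independent of $\eta$. Thus $c(\lambda\chi+\kappa|\xi|^2)=\chi+O(\eta)+o(1)$. Letting $\eta\to0$ gives (6.3).

*All directions.* Differentiate $\langle h,(z'+T)^{-1}h\rangle_k$ in $k_i$, using Theorem 5.1 with $n=e_i$. The vectors $(z'+T)^{-1}h$ and $(z'+T^*)^{-1}h$ have norm at most $C/z'$ and seminorm $[\cdot]$ at most $C/\sqrt{z'}$. By Lemma 5.2, the derivative is $O(z'^{-3/2})$.

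By (6.1) with $z=\lambda\varepsilon^2$, the left side of (6.3) is therefore Lipschitz in $\xi$, uniformly in small $\varepsilon$. So (6.3) holds for all $\xi$.

*Strong convergence.* The left side of (6.3) is analytic and locally uniformly bounded in $\operatorname{Re}\lambda>0$. By Vitali's theorem we may differentiate (6.3) in $\lambda$. This gives

$$\langle Ru,u\rangle=\langle h,(\lambda-\varepsilon^{-2}L)^{-2}h\rangle\to\frac\chi{(\lambda+D|\xi|^2)^2}.$$

Since $\|u-Ru\|\le C[u]\to0$, $\|u\|^2$ has the same limit. Together with (6.3), this proves the claim. ∎

**Proof of Theorem 1(ii).** The proposition says that $\|(\varepsilon^{-2}L+D|\xi|^2)u\|\to0$. By Duhamel's formula, $\|P_{1/\varepsilon^2}u-e^{-D|\xi|^2}u\|\to0$. The same then holds with $h$ in place of $u$. Pair with $h$ and take $\varepsilon=t^{-1/2}$. ∎

## 7. Convergence of the fluctuation field

For real $G\in\mathcal S$ and $f\in\mathcal B$, put $Y^\varepsilon(G;f)=\varepsilon^{d/2}\sum_xG(\varepsilon x)\tau_xf$ and $Y^\varepsilon(G)=Y^\varepsilon(G;h)$. Plancherel's formula reads

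$$\langle Y^\varepsilon(G;f),Y^\varepsilon(G';g)\rangle=\int_{[-\pi/\varepsilon,\pi/\varepsilon]^d}\overline{\hat G_\varepsilon(\xi)}\,\hat G'_\varepsilon(\xi)\,\langle f,g\rangle_{\varepsilon\xi}\frac{d\xi}{(2\pi)^d},\tag{7.1}$$

where $\hat G_\varepsilon(\xi)=\varepsilon^d\sum_xG(\varepsilon x)e^{-i\varepsilon\xi\cdot x}$. On the domain of integration, $\hat G_\varepsilon$ decays rapidly, uniformly in $\varepsilon$. In particular (7.1) tends to $\langle f,g\rangle_0\int GG'$.

Let $u^\varepsilon=(1-\varepsilon^{-2}L)^{-1}Y^\varepsilon(G-D\Delta G)$. Apply (7.1) to the functions $P_th$ and integrate in time. Proposition 6.2 and dominated convergence give

$$u^\varepsilon-Y^\varepsilon(G)\to0,\qquad\varepsilon^{-2}Lu^\varepsilon-Y^\varepsilon(D\Delta G)\to0\qquad\text{in }L^2(\mu).\tag{7.2}$$

Since $\mathcal C$ is a core, we may replace $u^\varepsilon$ by a real element of $\mathcal C$ that still satisfies (7.2). It follows that

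$$\varepsilon^{-2}\mathcal D(u^\varepsilon)\to\kappa\|\nabla G\|^2.\tag{7.3}$$

### Step 1: positivity of κ

By Lemma 4.2, $p_{e_1}^2-p_0^2=X_{0e_1}(p_0p_{e_1})\in\mathcal N$. So there are finitely many $\phi,\phi_x\in\mathcal C^\infty$ with

$$p_{e_1}^2-p_0^2=L^*\phi+\sum_xS_x\phi_x.$$

Apply $\varepsilon^{-1}Y^\varepsilon(\partial_1G;\cdot)$ and pair with $u^\varepsilon$. By summation by parts and (7.2), the left side tends to $\beta^{-2}\|\partial_1G\|^2$. The right side is at most

$$C\varepsilon^{-1}\|Lu^\varepsilon\|+C\varepsilon^{-1}\mathcal D(u^\varepsilon)^{1/2}.$$

If $\kappa=0$, this tends to zero by (7.2) and (7.3), a contradiction. This completes the proof of Theorem 1(i).

### Step 2: the jumps of $u^\varepsilon$

Let $v^\varepsilon=Y^\varepsilon(G;v)$, with $v$ from (6.2), and let $g^\varepsilon=u^\varepsilon-v^\varepsilon$. We claim

$$\limsup_{\varepsilon\to0}\varepsilon^{-2}\mathcal D(g^\varepsilon)\le C\eta.\tag{7.4}$$

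Summation by parts gives, in $L^2$,

$$v^\varepsilon=Y^\varepsilon(G)+\varepsilon\sum_iY^\varepsilon(\partial_iG;f_i)+o(\varepsilon),\qquad Lv^\varepsilon=\varepsilon\sum_iY^\varepsilon(\partial_iG;\tilde j_i)+o(\varepsilon).$$

In particular $g^\varepsilon\to0$. Write

$$\mathcal D(g^\varepsilon)=-\langle g^\varepsilon,Lu^\varepsilon\rangle+\langle Ru^\varepsilon,Lv^\varepsilon\rangle-\langle Rv^\varepsilon,Lv^\varepsilon\rangle+\langle(1-R)g^\varepsilon,Lv^\varepsilon\rangle.$$

The first term is $o(\varepsilon^2)$. The second equals $\langle Lu^\varepsilon,Rv^\varepsilon\rangle=-\varepsilon^2\kappa\|\nabla G\|^2+o(\varepsilon^2)$. For the third, use $L^*Y^\varepsilon(G)=-LY^\varepsilon(G)$ and Lemma 6.1:

$$\varepsilon^{-2}\langle Rv^\varepsilon,Lv^\varepsilon\rangle\to\sum_{i,l}\big(\langle Rf_i,\tilde j_l\rangle_0-\langle j_i,f_l\rangle_0\big)\int\partial_iG\,\partial_lG=-\kappa\|\nabla G\|^2+O(\eta).$$

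Finally, $\|\tilde j_i\|_0\le C\eta$ because $T$ is bounded. By (4.3), the fourth term is at most $(C\eta+o(1))\varepsilon\,\mathcal D(g^\varepsilon)^{1/2}$. This proves (7.4).

The Gaussian Poincaré inequality gives $\|S_xf_i\|\le C\|\partial_{p_x}f_i\|\le C_\eta e^{-\delta|x|}$. So $\Xi_i=\sum_yS_0\tau_yf_i$ converges in $L^2$. Put

$$a_x=\varepsilon^{1+d/2}\,\nabla G(\varepsilon x)\cdot\tau_x\Xi.$$

Since flips do not change the energies, $\sum_x\|S_xv^\varepsilon-a_x\|^2=o(\varepsilon^2)$. With (7.4),

$$\limsup_{\varepsilon\to0}\varepsilon^{-2}\sum_x\|S_xu^\varepsilon-a_x\|^2\le C\eta.\tag{7.5}$$

### Step 3: convergence of the generator

Let $\Theta(a)=e^{ia}-1-ia$. Then

$$Le^{iu^\varepsilon}=e^{iu^\varepsilon}\Big(iLu^\varepsilon+\gamma\sum_x\Theta(S_xu^\varepsilon)\Big).$$

We use the bounds

$$|\Theta(a)-\Theta(b)|\le|a-b|(|a|+|b|),\qquad|\Theta(a)+a^2/2|\le\min(a^2,|a|^3).$$

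The measure $\mu$ is mixing by (3.4). By the second bound and the spatial ergodic theorem, $\gamma\varepsilon^{-2}\sum_x\Theta(a_x)$ converges in $L^1$ to the constant $-\frac\gamma2\lim\varepsilon^{-2}\sum_x\|a_x\|^2$. By (7.3) and (7.5), this constant is $-\kappa\|\nabla G\|^2+O(\sqrt\eta)$.

By the first bound and (7.5), replacing $a_x$ by $S_xu^\varepsilon$ costs $O(\sqrt\eta)$ in $L^1$. Since $\eta$ is arbitrary,

$$\varepsilon^{-2}Le^{iu^\varepsilon}-e^{iY^\varepsilon(G)}\big(iY^\varepsilon(D\Delta G)-\kappa\|\nabla G\|^2\big)\to0\quad\text{in }L^1(\mu).\tag{7.6}$$

### Step 4: tightness

We use the forward–backward martingale decomposition (see [KLO]). Let $J=\varepsilon^{-1}LY^\varepsilon(G)$. It has the form $\sum_xp_xb_x(q)$, with $\sum_x\|b_x\|_{L^4}^2\le C$. Hence $\|J\|_{L^4}\le C$ and $(L+L^*)J=-4\gamma J$.

It follows that $4\gamma\int_0^tJ(\omega(s))ds=M_t+M_t^*$. Here $M$ and $M^*$ are the Dynkin martingales of $J$ for the process and for its time reversal on $[0,t]$. They jump by $-2p_xb_x$ at rate $\gamma$. The Burkholder–Rosenthal inequality bounds their fourth moments by $C(t^2+t)$. Combining this with the trivial bound,

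$$\mathbb E\Big(\int_0^tJ(\omega(s))ds\Big)^4\le C\min(t^2+t,t^4)\le Ct^2.$$

Thus $\mathbb E|Y_t^\varepsilon(G)-Y_s^\varepsilon(G)|^4\le C|t-s|^2$. By Kolmogorov's criterion, each real process $Y^\varepsilon_\cdot(G)$ is tight. By Mitoma's theorem [M], this implies tightness in $C([0,t_0];\mathcal S')$.

### Step 5: identification of the limit

Let $Y$ be a limit point, taken diagonally over $t_0$. It is stationary, and $\mathbb EY_0(G)^2\le\chi\|G\|^2$. By (7.2) and (7.6),

$$e^{iY_t(G)}-\int_0^te^{iY_s(G)}\big(iY_s(D\Delta G)-\kappa\|\nabla G\|^2\big)ds$$

is a martingale for every $G$. This is the Holley–Stroock martingale problem [HSt]. For any solution, $Y_{s+t}(G)-Y_s(e^{tD\Delta}G)$ is independent of the past up to time $s$, and is centred Gaussian with variance

$$2\kappa\int_0^t\|\nabla e^{rD\Delta}G\|^2dr=\chi\big(\|G\|^2-\|e^{tD\Delta}G\|^2\big).$$

Letting $t\to\infty$ shows that the stationary marginal is white noise of variance $\chi$. This determines the law of $Y$ and proves Theorem 1(iii). ∎

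## 8. The unpinned chain

Let $d=1$ and $W=0$, with $V$ as in (A). Use the variables $\omega_x=(r_x,p_x)$, where $r_x=q_{x+1}-q_x$. For $P\in\mathbb R$, let $\mu$ be the product measure with one-site density proportional to $e^{-\beta(p^2/2+V(r)-Pr)}$. The conserved densities and their currents are

$$h^1=r_0,\quad j^1=-p_1;\qquad h^2=\tfrac12p_0^2+V(r_0),\quad j^2=-p_1V'(r_0).$$

Let $\chi$ be the covariance matrix of $(h^1,h^2)$.

**Theorem 3.** *The matrix $\kappa_{ab}=\lim_{z\downarrow0}\langle j^a,(z-L)^{-1}j^b\rangle_0$ exists and is symmetric and positive definite. The pair of centred fluctuation fields converges, as in Theorem 1(iii), to the stationary solution of*

$$\partial_tY=\kappa\chi^{-1}\Delta Y+\sqrt{2\kappa}\,\nabla\dot{\mathcal W}.$$

*Proof.* The proof is the one above, with the following changes.

*Sections 2, 3 and 5.* Read $\partial_{q_x}$ in $A_x$ as $\partial_{r_{x-1}}-\partial_{r_x}$, and take $L^\Lambda=\sum_{x\in\Lambda}(A_x+\gamma S_x)$. Use the Euclidean norm in $(r_x,p_x)$. The linearized equations have bounded coefficients, and $\mu$ is a uniformly log-concave product measure. So Proposition 2.1, Section 3, Lemmas 4.1 and 4.2, and Theorem 5.1 apply as before.

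*Lemma 4.3.* The functionals $\langle\cdot,p_0^2\rangle_0$ and $\langle\cdot,V'(r_0)\rangle_0$ are independent on the span of $h^1,h^2$, because

$$\langle h^1,p_0^2\rangle_0=0,\qquad\langle h^2,p_0^2\rangle_0=\beta^{-2},\qquad\langle h^1,V'(r_0)\rangle_0=\beta^{-1}.$$

So we may normalize $\ell(p_0^2)=\ell(V'(r_0))=0$. The earlier argument gives $\ell(\partial_{p_x}^*f)=0$ and $\ell(\partial_{r_x}^*f)=\ell(\partial_{r_y}^*f)$. For distant $y$, $\partial_{r_y}^*f=\beta(V'(r_y)-P)f$. Its image under $\ell$ tends to zero, by the argument used for $g_y$. Hence $\ell$ annihilates all divergences, and $\ker T$ is spanned by $h^1,h^2$. Corollary 5.3 then holds for $g_s$ orthogonal to both.

*Section 6.* Lemma 6.1 gives a corrector for each current, and $L^*=RLR$ makes $\kappa$ symmetric. In Proposition 6.2, write the resolvent applied to $h^a$ as $\sum_bc_{ba}h^b+g^a$. Testing against both corrected densities gives $(\lambda\chi+\xi^2\kappa)c\to\chi$. Strong convergence follows as before.

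*Section 7.* Use $\mathbb R^2$-valued $G$, replacing $D\Delta G$ by $\chi^{-1}\kappa G''$ and $\kappa\|\nabla G\|^2$ by $\int G'\cdot\kappa G'$. In Step 1, use also $V'(r_1)-V'(r_0)=Ap_1\in\mathcal N$. If $\alpha\cdot\kappa\alpha=0$, that step shows that both functionals above vanish on $\alpha_1h^1+\alpha_2h^2$. Hence $\alpha=0$. The remaining steps are unchanged. ∎
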